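\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}_{\mathrm{rad}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Large data collapse for the Zakharov system]{Finite time blow up for the
energy critical\\ Zakharov system: every intense radial packet collapses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for the critical 4D Zakharov system every radial Langmuir packet
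collapses once its amplitude is large. More precisely, let $u_0\in H^1(\R^4)$ be
radial and nonzero, and fix arbitrary radial ion data of finite energy. Then for
all sufficiently large $\mu$ the solution with $\psi(0)=\mu u_0$ blows up in
finite time, in both time directions. The required amplitude is uniform in the
ion sound speed $c\geq1$. No sign condition on the energy is imposed: for an
initially undisturbed plasma the energy is $\mu^2\|\nabla u_0\|_{L^2}^2$, which
is positive and arbitrarily large. In three dimensions we obtain the same
conclusion for data which are analytic in a strip, and for arbitrary data if
$c\geq\mu$. The proof compares a lower and an upper bound for the time integral
of the energy norm. The two bounds contain the same power of $\mu$, and a
hole-filling iteration in time separates them by a power of $\log\mu$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

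The Zakharov system \cite{Zak} couples the envelope $\psi:\R^{1+d}\to\mathbb C$
of a Langmuir wave to the ion density $n:\R^{1+d}\to\R$ of the plasma which
carries it. With ion sound speed $c\geq1$ and the sign convention of \cite{KS1},
it reads
\begin{equation}\label{Z2}
\begin{cases}
\;i\partial_t\psi+\Delta\psi=-n\psi,\\[2pt]
\;(-c^{-2}\partial_t^2+\Delta)n=\Delta(|\psi|^2).
\end{cases}
\end{equation}
We consider $d\in\{3,4\}$. In terms of the ion velocity $v=\nabla\Phi$, the
system takes the first order form
\begin{equation}\label{Z}
i\partial_t\psi+\Delta\psi=-n\psi,\qquad
\partial_tn=-c\dv v,\qquad
\partial_tv=c\nabla(|\psi|^2-n),
\end{equation}
where $\|v\|_{L^2}=c^{-1}\|\partial_tn\|_{\dot H^{-1}}$. The flow preserves the
mass $M=\|\psi\|_{L^2}^2$ and the energy
\begin{equation}\label{energy}
E=\int_{\R^d}|\nabla\psi|^2+\tfrac12n^2+\tfrac12|v|^2-n|\psi|^2\,dx.
\end{equation}
We work in the radial energy space
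\[
\cE:=\big\{(\psi,n,\nabla\Phi)\;\big|\;\psi\in H^1,\ n\in L^2,\
\Phi\in\dot H^1\text{ radial},\ n,\Phi\text{ real}\big\}.
\]
Data in $\cE$ give rise to a maximal solution on an interval $(-T_-,T_+)$, see
Proposition \ref{prop:lwp}. By blow up in finite time we mean that $T_+$ or
$T_-$ is finite.

Zakharov's prediction in \cite{Zak} is that Langmuir waves of sufficient
\emph{intensity} dig cavities in the plasma, and that these cavities collapse in
finite time. In the subsonic limit $c\to\infty$, see \cite{SW}, \cite{MN1}, the
system becomes the focusing cubic Schr\"odinger equation. There the prediction
follows from the virial arguments of Glassey \cite{Gla} and Ogawa--Tsutsumi
\cite{OT}, because large multiples of any nonzero function have negative energy.
For \eqref{Z} this reasoning is not available, since \emph{the energy
\eqref{energy} is only quadratic in $\psi$}. If a packet $\mu u_0$ is placed in
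an undisturbed plasma, that is $n=v=0$ at $t=0$, then
\begin{equation}\label{positive}
E=\mu^2\|\nabla u_0\|_{L^2}^2\longrightarrow+\infty\qquad\text{as }\mu\to\infty.
\end{equation}

Particular blow up solutions were constructed by Glangetas--Merle \cite{GM} for
$d=2$ and by Yin \cite{Yin} for $d=3$. Concerning general criteria, Merle
\cite{Mer} showed for $d=2,3$ that radial solutions with $E<0$ blow up in finite
or infinite time, and Liu \cite{Liu} recently proved that they blow up in finite
time. For radial solutions in $d=3$, blow up in finite or infinite time is also
known on the unstable side of the ground state, below and slightly above its
mass-energy level, see Guo--Nakanishi--Wang \cite{GNW} and Guo--Nakanishi
\cite{GN3}.

\subsection{The energy-critical Zakharov system}
In dimension $d=4$ the system has the static solution $(\psi,n,v)=(W,W^2,0)$,
where $W=(1+|x|^2/8)^{-1}$. The following is known.
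\begin{itemize}\setlength\itemsep{3pt}
\item[$\circ$] For fixed ion data of any size, sufficiently small Schr\"odinger
data lead to global scattering solutions, by Candy--Herr--Nakanishi \cite{CHN1}.
\item[$\circ$] Below the energy of the ground state, solutions with
$\|(n,v)\|_{L^2}<\|W^2\|_{L^2}$ are global and scatter. This is due to
Guo--Nakanishi \cite{GN4} in the radial case, and to Candy--Herr--Nakanishi
\cite{CHN2} and Candy--Nakanishi \cite{CN} in general.
\item[$\circ$] Below the same energy, radial solutions with
$\|(n,v)\|_{L^2}>\|W^2\|_{L^2}$ blow up in finite or infinite time \cite{GN4}.
\item[$\circ$] Slightly above this energy, Krieger--Schmid \cite{KS1},
\cite{KS2} constructed solutions which blow up in finite time by concentrating
the ground state. Their passage from approximate to exact solutions uses
spectral assumptions.
\end{itemize}
None of these results describes the large data in \eqref{positive}.

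\medskip
\noindent\textbf{Our result}. We show that the collapse predicted by Zakharov
takes place for \emph{every} radial profile and \emph{every} radial initial
state of the ions. Given $A\geq1$, we consider $(u_0,n_0,v_0)\in\cE$ such that
\begin{equation}\label{class}
\|u_0\|_{H^1}+\|n_0\|_{L^2}+\|v_0\|_{L^2}\leq A,\qquad
\|u_0\|_{L^2(|x|\leq A)}\geq A^{-1}.
\end{equation}
Each element of $\cE$ with $u_0\neq0$ satisfies \eqref{class} for all large $A$.
The theorems below are proved in the last Section \ref{sec:final}.

\begin{Th}\label{th:4d}
Let $d=4$ and $A\geq1$. There exist $\mu_0,C>0$, depending only on $A$, with the
following property. If $c\geq1$, $\mu\geq\mu_0$ and $(u_0,n_0,v_0)\in\cE$
satisfies \eqref{class}, then the solution of \eqref{Z} with data
$(\mu u_0,n_0,v_0)$ blows up in finite time in both directions, and
\[
T_\pm\leq C\mu^{2/3}.
\]
\end{Th}

In the physical dimension we need one of two further hypotheses. The first
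covers, for instance, Gaussian packets in an undisturbed plasma.

\begin{Th}\label{th:3d}
Let $d=3$ and $A\geq1$. There exist $\mu_0,C>0$, depending only on $A$, with the
following property. Let $c\geq1$, $\mu\geq\mu_0$, let $(u_0,n_0,v_0)\in\cE$
satisfy \eqref{class}, and assume that either
\begin{equation}\label{analytic}
\big\|e^{|\nabla|/A}(u_0,n_0,v_0)\big\|_{L^2}\leq A
\end{equation}
or $c\geq\mu$. Then the solution of \eqref{Z} with data $(\mu u_0,n_0,v_0)$
satisfies $T_\pm\leq C\mu$.
\end{Th}

Both theorems rest on an a priori estimate for the quantities
\begin{equation}\label{Ky}
\cK(t):=\|\nabla\psi(t)\|_{L^2}^2+\|n(t)\|_{L^2}^2+\|v(t)\|_{L^2}^2,\qquad
y(t):=\int_0^t\cK(s)\,ds.
\end{equation}

\begin{Th}\label{th:apriori}
Let $d\in\{3,4\}$ and $A\geq1$. There exist $C_*\geq1$ and $\kappa>0$, depending
only on $A$, with the following property. Let $c\geq1$, $\Lambda\geq2$, and let
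$(\psi_0,n_0,v_0)\in\cE$ satisfy
\begin{equation}\label{size}
\|\psi_0\|_{H^1}^2\leq\Lambda,\qquad\|n_0\|_{L^2}+\|v_0\|_{L^2}\leq A.
\end{equation}
If the corresponding solution has $T_+>C_*\Lambda^{\frac1{d-1}}$, then
\begin{equation}\label{apriori}
y(1)\leq C_*\,\Lambda^{\frac d{d-1}}(\log\Lambda)^{-\kappa}.
\end{equation}
\end{Th}

\begin{Rem}
Together with \cite{CHN1}, Theorem \ref{th:4d} determines the dynamics at both
ends of each ray $\mu\mapsto(\mu u_0,n_0,v_0)$ in $\cE$ with $u_0\ne0$:
scattering for small $\mu$ and collapse for large $\mu$. Since $\mu_0$ depends
only on $A$, the collapse persists under radial perturbations of the data in the
energy norm.
\end{Rem}

\begin{Rem}
The argument does not identify the profile or the rate of the singularity, and
for $d=4$ it does not decide between type I and type II. Radial symmetry is used
in an essential way in \eqref{strauss}. For $d=3$ we do not reach the full
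analogue of Theorem \ref{th:4d}: the case of data without analyticity and
$c<\mu$ is left open.
\end{Rem}

\subsection{Outline of the paper and notation}
\emph{Outline}. Let $\Lambda\sim\mu^2$ and
\[
L:=\Lambda^{\frac1{d-1}}.
\]
This is the radius at which the error of the localized virial identity becomes
comparable to $\Lambda$. We divide the time axis into three regions.

In the \emph{initial region} $t\lesssim1$, treated in Section
\ref{sec:initial}, we prove a lower bound for $y$. Suppose the packet leaves a
fixed ball after a time $\tau$. Moving it this fast contributes at least
$\mu^2/\tau$ to $y(1)$, while the sound it emits before leaving contributes at
least $\mu^4\tau^2$. Whatever $\tau$ is, we obtain $y(1)\gtrsim\mu^{8/3}$. Under
the hypotheses of Theorem \ref{th:3d} this improves to $y(1)\gtrsim\mu^3$.

In the \emph{remote region} $t\gtrsim L$, treated in Section \ref{sec:remote},
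we show that a solution which survives for a time $C_*L$ satisfies
$y(L)\lesssim\Lambda L$. Here we use Merle's localized virial \cite{Mer} along a
radius which shrinks to zero in finite time. The idea of the shrinking radius,
with its integrating factor, is due to Liu \cite{Liu}. We add to the virial a
correction of the kind used in \cite{GNW}, \cite{GN4}, written in local form.

Now $\Lambda L\sim\mu^{8/3}$ if $d=4$ and $\Lambda L\sim\mu^3$ if $d=3$, so
these two bounds do not contradict each other. The main new step concerns the
\emph{intermediate region} $1\lesssim t\ll L$ in Section \ref{sec:inter}. A
large value of $y$ at an early time makes the virial very negative. We compare
the virial with a second functional whose derivative does not contain the
interaction $n|\psi|^2$, and conclude that $y$ has to grow by a fixed factor
between the times $\sigma^{2d-1}L$ and $3\sigma L$. This has the form of
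Widman's hole-filling inequality \cite{Wid}. It can be applied about
$\log\log\Lambda$ times, which gives the logarithm in \eqref{apriori}.

\medskip
\noindent\emph{Notation}. We write $r=|x|$, $\rho=|\psi|^2$,
$j=\im(\bar\psi\nabla\psi)$ and $\|\cdot\|=\|\cdot\|_{L^2(\R^d)}$. Integrals
without limits are taken over $\R^d$. All constants, including those implicit
in $\lesssim$, may depend on $A$ but \emph{never on $c$, $\mu$, $\Lambda$ or
$R$}. We regard $\dot H^1$ as a subspace of $L^{2d/(d-2)}$, so that $\Phi$ is
determined by $v$. Hardy's inequality gives
\begin{equation}\label{hardy}
\|r^{-1}\Phi\|\lesssim\|v\|,\qquad\|r^{-1}\psi\|\lesssim\|\nabla\psi\|.
\end{equation}

We use the Cauchy theory in the following form, see \cite{BC}, \cite{GTV},
\cite{MN2} for $d=3$ and \cite{CHN1} for $d=4$. The case of general $c$ reduces
to $c=1$ through the scaling $(c\psi,c^2n,c^2v)(c^2t,cx)$.

\begin{Prop}\label{prop:lwp}
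Let $d\in\{3,4\}$. Data in $\cE$ determine a maximal solution of \eqref{Z} in
$C((-T_-,T_+);\cE)$, which conserves $M$ and $E$. For $d=3$ it is unique among
solutions which are continuous in $H^1\times L^2\times L^2$. For $d=4$ it is
unique among those with $\psi\in L^2_{t,\mathrm{loc}}W^{1/2,4}_x$. If the data
belong to $H^\infty$, then so does the solution throughout its lifespan. If a
sequence of data converges in $\cE$, then on any compact subinterval of the
lifespan of the limit the solutions eventually exist and converge uniformly in
$\cE$.
\end{Prop}

Thus it suffices to verify the identities below for $H^\infty$ solutions. In
integrated form, all their terms are continuous with respect to the energy norm.

\section{The initial region $t\lesssim1$}\label{sec:initial}

In this section the data are $(\mu u_0,n_0,v_0)$, where $\mu\geq1$ and
\eqref{class} holds. We assume $T_+>1$ and set
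\[
Z:=1+y(1).
\]
We fix a smooth function $0\leq\zeta\leq1$ with $\zeta=1$ for $r\leq A$,
$\zeta=0$ for $r\geq A+2$ and $|\nabla\zeta|\leq1$. In particular
$\|\zeta\psi(0)\|\geq\mu/A$.

\subsection{Emission of sound}
We first bound $Z$ from below in terms of the time which the packet spends near
the origin.

\begin{Lemma}\label{lem:sound}
Let $0<\tau\leq\frac12$ and suppose that $\|\zeta\psi(t)\|\geq\mu/(2A)$ for
$0\leq t\leq\tau$. Then
\[
Z\gtrsim\mu^4\min\{\tau,c\tau^2\}.
\]
\end{Lemma}

\begin{proof}
Put $t_0:=\max\{\tau,\frac1{2c}\}\leq\frac12$, and choose $t_1\in[t_0,2t_0]$
with $\|v(t_1)\|^2\leq Z/t_0$. The last equation in \eqref{Z} gives
\begin{equation}\label{Phi}
\Phi(t)=\Phi(0)+c\int_0^t(\rho-n)(s)\,ds.
\end{equation}
Indeed, the two sides have the same gradient and belong to $L^{2d/(d-2)}+L^2$.
We test \eqref{Phi} at $t=t_1$ with $\zeta^2$. Since $\rho\geq0$, we obtain from
\eqref{hardy}
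\begin{align*}
\frac{\mu^2\tau}{4A^2}\leq\int_0^{t_1}\!\!\int\zeta^2\rho
&=\frac1c\int\zeta^2\big(\Phi(t_1)-\Phi(0)\big)+\int_0^{t_1}\!\!\int\zeta^2n\\
&\lesssim\frac1c\big((Z/t_0)^{1/2}+1\big)+(t_0Z)^{1/2}.
\end{align*}
As $c^{-1}\leq2t_0$ and $Z/t_0\geq1$, the right side is $\lesssim(t_0Z)^{1/2}$.
Hence $Z\gtrsim\mu^4\tau^2/t_0$, which is the claim.
\end{proof}

\begin{Prop}\label{prop:lower}
For $d\in\{3,4\}$ there holds $Z\gtrsim\min\{\mu^3,c^{1/3}\mu^{8/3}\}$.
\end{Prop}

\begin{proof}
From $\partial_t\rho=-2\dv j$ we have
\[
\Big|\frac d{dt}\|\zeta\psi\|^2\Big|=4\Big|\int\zeta\nabla\zeta\cdot j\Big|
\leq4\|\zeta\psi\|\,\|\nabla\psi\|.
\]
Therefore $\|\zeta\psi(t)\|\geq\mu/A-2(tZ)^{1/2}$ on $[0,1]$, and Lemma
\ref{lem:sound} applies with
\[
\tau=\min\Big\{\frac12,\frac{\mu^2}{16A^2Z}\Big\}.
\]
If $\tau=\frac12$, it gives $Z\gtrsim\mu^4$. Otherwise it gives
$Z\gtrsim\min\{\mu^6Z^{-1},c\mu^8Z^{-2}\}$. The claim follows in both cases.
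\end{proof}

\subsection{Analytic data}
This subsection is needed only for Theorem \ref{th:3d}. For analytic data we
can follow the solution during the time $(c\mu)^{-1/2}$ by a WKB ansatz. We use
a complex amplitude as in Grenier \cite{Gre} and analytic norms as in G\'erard
\cite{Ger}.

We recall the abstract Cauchy--Kowalevski theorem of Nishida \cite{Nis}. Let
$B_\beta$, $0\leq\beta\leq\beta_0$, be Banach spaces with
$B_\beta\subset B_{\beta'}$ and $\|\cdot\|_{\beta'}\leq\|\cdot\|_\beta$ for
$\beta'\leq\beta$. Suppose that for all $\beta'<\beta$ the map $F$ is continuous
from $[-1,1]\times\{\|z\|_\beta<1\}$ to $B_{\beta'}$ and satisfies
\begin{equation}\label{nishida}
\|F(s,z)-F(s,\tilde z)\|_{\beta'}\leq\frac{K\|z-\tilde z\|_\beta}{\beta-\beta'},
\qquad\|F(s,0)\|_{\beta'}\leq\frac K{\beta_0-\beta'}.
\end{equation}
Then $\partial_sz=F(s,z)$, $z(0)=0$, has a solution
$z\in C^1([0,s_0];B_{\beta_0/2})$ with $\|z(s)\|_{\beta_0/2}<1$, where $s_0>0$
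depends only on $K$ and $\beta_0$.

\begin{Prop}\label{prop:analytic}
Let $d=3$, $1\leq c\leq\mu$, and assume \eqref{analytic}. Then $Z\gtrsim\mu^3$.
\end{Prop}

\begin{proof}
Let $h:=(c\mu)^{-1/2}$, so that $h\leq ch\leq1$, and let $s=t/h$. We look for
the solution in the form
\begin{equation}\label{wkb}
\psi=\mu\,a(s,x)e^{iS(s,x)/h},\qquad n=h^{-2}N(s,x),\qquad
v=c^{-1}h^{-3}w(s,x),
\end{equation}
with $a$ complex and $S,N,w$ real. Since $c^2\mu^2h^4=1$, substitution shows
that \eqref{wkb} solves \eqref{Z} provided that $U=\nabla S$,
$\partial_sS=N-|U|^2$, and
\begin{equation}\label{hydro}
\begin{aligned}
\partial_sa-ih\Delta a&=-2U\cdot\nabla a-a\dv U,&\qquad
\partial_sU&=\nabla(N-|U|^2),\\
\partial_sN&=-\dv w,&
\partial_sw&=\nabla(|a|^2-c^2h^2N).
\end{aligned}
\end{equation}
The initial value of $(a,U,N,w)$ is $z_0:=(u_0,0,h^2n_0,ch^3v_0)$.

We take $\beta_0=1/(2A)$ and the norms
$\|f\|_\beta=\|e^{\beta\langle\xi\rangle}\langle\xi\rangle^2\hat f\|_{L^2(\R^3)}$.
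They satisfy
\[
\|fg\|_\beta\lesssim\|f\|_\beta\|g\|_\beta,\qquad
\|\bar f\|_\beta=\|e^{ihs\Delta}f\|_\beta=\|f\|_\beta,\qquad
\|\nabla f\|_{\beta'}\leq\frac{\|f\|_\beta}{\beta-\beta'},
\]
and $\|z_0\|_{\beta_0}\lesssim1$ by \eqref{analytic}. Each term on the right of
\eqref{hydro} is at most quadratic, contains exactly one derivative, and has a
bounded coefficient. Hence the equation for
$z:=(e^{-ihs\Delta}a,U,N,w)-z_0$ satisfies \eqref{nishida} with $K\lesssim1$.
We obtain a solution of \eqref{hydro} which is bounded in $B_{\beta_0/2}$ on an
interval $[0,s_0]$, where $s_0$ and the bound depend only on $A$.

Define $S:=\int_0^s(N-|U|^2)\,ds'$, so that $\nabla S=U$. Then \eqref{wkb} is an
$H^\infty$ solution of \eqref{Z} with the prescribed data. By uniqueness it
agrees with the given solution on their common interval of existence. The first
equation of \eqref{hydro} gives $\|a(s)-u_0\|\lesssim s$. Thus there is
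$0<s_1\leq\min\{s_0,\frac12\}$, depending only on $A$, such that
\[
\|\zeta\psi(t)\|=\mu\|\zeta a(t/h)\|\geq\frac\mu{2A},\qquad0\leq t\leq s_1h.
\]
Lemma \ref{lem:sound} now yields
$Z\gtrsim\mu^4\min\{h,ch^2\}=\mu^4ch^2=\mu^3$.
\end{proof}

\section{The intermediate region $1\lesssim t\ll L$}\label{sec:inter}

In this section and the next we assume only \eqref{size}, with $\Lambda\geq2$.
The embedding $H^1\subset L^4$ and the definition of $L$ give
\begin{equation}\label{basic}
M\leq\Lambda,\qquad|E|+\cK(0)\lesssim\Lambda,\qquad
1\leq L\leq\Lambda,\qquad\Lambda^3=\Lambda L^{2d-2}.
\end{equation}

\subsection{Two localized virial functionals}
Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and
$\chi=0$ on $[2,\infty)$, and let $\varphi(s)=\int_0^s\chi$. For $R>0$ we set
\[
\chi_R:=\chi(r/R),\qquad X_R:=R\varphi(r/R)\frac xr,\qquad
D_R:=\dv X_R=\chi_R+(d-1)\frac Rr\varphi(r/R).
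\]
Since $0\leq\varphi(s)\leq s$, we have
\begin{equation}\label{D}
\chi_R\leq D_R\leq d-1+\chi_R,\qquad D_R=d\ \text{ for }r\leq R.
\end{equation}
Since $\varphi$ is constant on $[2,\infty)$, we also have, for
$g\in\{\chi_R,D_R\}$,
\begin{equation}\label{weights}
\begin{gathered}
|X_R|\lesssim R,\qquad|\partial_RX_R|\lesssim1,\qquad
|\Delta D_R|\lesssim\min\{R^{-2},r^{-2}\},\\
|g|\lesssim\min\{1,R/r\},\qquad|\nabla g|+|\partial_Rg|\lesssim r^{-1}.
\end{gathered}
\end{equation}
By \eqref{hardy} it follows that
\begin{equation}\label{gPhi}
\|g\Phi\|\lesssim R\|v\|,\qquad
\|\nabla(g\Phi)\|+\|\Phi\nabla g\|+\|\Phi\,\partial_Rg\|\lesssim\|v\|.
\end{equation}
We now define
\[
P_R:=\int X_R\cdot\Big(j+\frac1c\,nv\Big),\qquad Q[g]:=\frac1c\int g\,n\,\Phi.
\]
The first identity of the next lemma is the one of Merle \cite{Mer}.

\begin{Lemma}\label{lem:identities}
For $R>0$ and $g\in\{\chi_R,D_R\}$ there holds
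\begin{align}
\partial_tP_R&=\int\chi_R\big(2|\nabla\psi|^2+|v|^2\big)
+D_R\big(\tfrac12n^2-\tfrac12|v|^2-n\rho\big)-\tfrac12\rho\,\Delta D_R,
\label{dP}\\
\partial_tQ[g]&=\int g\big(|v|^2-n^2+n\rho\big)+\Phi\nabla g\cdot v.\label{dQ}
\end{align}
\end{Lemma}

\begin{proof}
From \eqref{Z} and the fact that $v$ is a gradient, we obtain
\begin{align*}
\partial_tj&=-2\dv\re(\nabla\bar\psi\otimes\nabla\psi)
+\tfrac12\nabla\Delta\rho+\rho\nabla n,\\
\tfrac1c\,\partial_t(nv)&=-\dv(v\otimes v)+\tfrac12\nabla(|v|^2-n^2)+n\nabla\rho.
\end{align*}
The last terms of the two lines add up to $\nabla(n\rho)$. We multiply the sum
by $X_R$ and integrate by parts. The vectors $\nabla\psi$ and $v$ point in the
radial direction, in which $\nabla X_R$ has the eigenvalue $\chi_R$. This gives
\eqref{dP}. By \eqref{Z} and \eqref{Phi},
\[
\partial_tQ[g]=\int v\cdot\nabla(g\Phi)+\int g\,n(\rho-n),
\]
which is \eqref{dQ}.
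\end{proof}

\begin{Def}\label{def:virials}
By \eqref{gPhi} we may fix an absolute constant $0<\theta\leq\frac16$ such that
$\theta\|\Phi\nabla\chi_R\|\leq\frac14\|v\|$ for all $R$ and $\Phi$. We set
\[
\cV_R:=P_R+\theta\,Q[\chi_R],\qquad\cL_R:=P_R+Q[D_R].
\]
\end{Def}

From \eqref{weights}, \eqref{gPhi} and $c\geq1$ we infer, with an absolute
constant $C_0$,
\begin{equation}\label{Vsize}
|\cV_R|+|\cL_R|\leq C_0R(\cK+\Lambda),\qquad
|\partial_R\cV_R|\leq C_0(\cK+\Lambda).
\end{equation}
Both partial derivatives of $(t,R)\mapsto\cV_R(t)$ are jointly continuous for
$R>0$, so this function is $C^1$.

The two functionals have complementary properties. The derivative of $\cV_R$ is
coercive, up to an error which is large for $R\ll L$. The derivative of $\cL_R$
has no sign, but it is free of this error.

\begin{Lemma}\label{lem:derivatives}
For $0<R\leq L$ we have
\begin{align}
\partial_t\cV_R&\leq-\tfrac\theta8\,\cK+C\Lambda\,(L/R)^{2d-2},\label{dV}\\
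|\partial_t\cL_R|&\lesssim\cK.\label{dL}
\end{align}
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:identities} and \eqref{energy},
\[
\partial_t\cV_R-(d-\theta)E=\int\alpha_1|\nabla\psi|^2+\alpha_2|v|^2+\alpha_3n^2
+\alpha_4n\rho+\theta\,\Phi\nabla\chi_R\cdot v-\tfrac12\rho\,\Delta D_R.
\]
In view of \eqref{D}, $d\geq3$ and $\theta\leq\frac16$, the coefficients satisfy
\begin{align*}
\alpha_1&=2\chi_R-d+\theta\leq-\tfrac56,\\
\alpha_2&=(1+\theta)\chi_R-\tfrac12D_R-\tfrac12(d-\theta)
\leq-1+\tfrac32\theta\leq-\tfrac34,\\
\alpha_3&=-\tfrac12(d-D_R)-\theta\chi_R+\tfrac\theta2
\leq-\tfrac12(1-\chi_R)-\theta\chi_R+\tfrac\theta2\leq-\tfrac\theta2,\\
\alpha_4&=(d-D_R)-\theta(1-\chi_R)\in[0,d],
\end{align*}
and $\alpha_4=0$ for $r\leq R$. The term with $\Phi$ is at most
$\frac14\|v\|^2$ by the choice of $\theta$. Using
$d|n|\rho\leq\frac\theta4n^2+\frac{d^2}\theta\rho^2$, we arrive at
\[
\partial_t\cV_R\leq-\frac\theta4\,\cK+\frac{d^2}\theta\int_{r>R}\rho^2
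+C\big(\Lambda+\Lambda R^{-2}\big).
\]
The radial inequality $r^{d-1}|\psi|^2\lesssim\|\psi\|\|\nabla\psi\|$ of Strauss
\cite{Str} gives
\begin{equation}\label{strauss}
\frac{d^2}\theta\int_{r>R}\rho^2\leq CR^{1-d}\Lambda^{3/2}\cK^{1/2}
\leq\frac\theta8\,\cK+C\Lambda^3R^{2-2d}.
\end{equation}
By \eqref{basic} and $R\leq L$, each of $\Lambda$, $\Lambda R^{-2}$ and
$\Lambda^3R^{2-2d}$ is at most $\Lambda(L/R)^{2d-2}$. This proves \eqref{dV}.

In the derivative of $\cL_R$ the terms containing $n\rho$ cancel, and there
remains
\[
\partial_t\cL_R=\int\chi_R\big(2|\nabla\psi|^2+|v|^2\big)
+\tfrac12D_R\big(|v|^2-n^2\big)+\Phi\nabla D_R\cdot v-\tfrac12\rho\,\Delta D_R.
\]
Hence \eqref{dL} follows from \eqref{weights} and \eqref{hardy}.
\end{proof}

The bound \eqref{Vsize} is too weak to pass from one functional to the other.
The next lemma improves on it for $t\ll R$, using that $n(t)-n_0$ is a
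divergence.

\begin{Lemma}\label{lem:difference}
For $R>0$ and $0\leq t<T_+$ there holds
\[
|\cL_R(t)-\cV_R(t)|\lesssim\big(R+(t\,y(t))^{1/2}\big)\,\cK(t)^{1/2}.
\]
\end{Lemma}

\begin{proof}
The difference equals $Q[g]$ with $g=D_R-\theta\chi_R$, and \eqref{gPhi} holds
for this $g$. Since $n(t)=n_0-c\dv\int_0^tv(s)\,ds$, we have
\begin{align*}
|Q[g](t)|&=\Big|\frac1c\int n_0\,g\Phi(t)
+\int_0^t\!\!\int v(s)\cdot\nabla\big(g\Phi(t)\big)\,dx\,ds\Big|\\
&\lesssim\Big(R\|n_0\|+\int_0^t\|v(s)\|\,ds\Big)\|v(t)\|.
\end{align*}
We conclude by \eqref{size} and the Cauchy--Schwarz inequality in $s$.
\end{proof}

\subsection{The hole-filling inequality}

\begin{Prop}\label{prop:hole}
There is $q\in[\frac12,1)$, depending only on $A$, with the following property.
If $T_+>L$, $0<\sigma\leq\frac13$ and $\sigma^{2d-1}L\geq1$, then
\begin{equation}\label{hole}
y(\sigma^{2d-1}L)\leq q\,y(3\sigma L)+\sigma\Lambda L.
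\end{equation}
\end{Prop}

\begin{proof}
We set
\[
t_0:=\sigma^{2d-1}L,\qquad R:=\sigma L,\qquad Y:=y(3R),\qquad
\delta:=Y-y(t_0),
\]
so that $1\leq t_0\leq R$ and $0\leq\delta\leq Y$. Both $[t_0,2t_0]$ and
$[2R,3R]$ are contained in $[t_0,3R]$. Hence there are $t_1\in[t_0,2t_0]$ and
$t_2\in[2R,3R]$ with
\begin{equation}\label{times}
\cK(t_1)\leq\delta/t_0,\qquad\cK(t_2)\leq\delta/R.
\end{equation}

\emph{Step 1: The interval $[0,t_1]$}. The time $t_0$ was chosen such that
$t_0(L/R)^{2d-2}=R$. Further $|\cV_R(0)|\lesssim\Lambda R$ by \eqref{basic} and
\eqref{Vsize}. Integrating \eqref{dV}, we therefore obtain
\begin{equation}\label{step1}
y(t_0)\leq y(t_1)\lesssim|\cV_R(t_1)|+\Lambda R.
\end{equation}

\emph{Step 2: Change of functional at $t_1$}. By Lemma \ref{lem:difference} and
\eqref{times},
\begin{equation}\label{step2}
|\cV_R(t_1)-\cL_R(t_1)|\lesssim\big(R+(t_0Y)^{1/2}\big)(\delta/t_0)^{1/2}
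\lesssim\Lambda R+(Y\delta)^{1/2}.
\end{equation}
In the last step we used $t_0\geq1$ and
$R\delta^{1/2}\leq R^2+\delta\leq\Lambda R+(Y\delta)^{1/2}$.

\emph{Step 3: The interval $[t_1,t_2]$}. By \eqref{dL}, \eqref{Vsize} and
\eqref{times},
\begin{equation}\label{step3}
|\cL_R(t_1)|\leq|\cL_R(t_2)|+C\int_{t_1}^{t_2}\cK\,dt\lesssim\Lambda R+\delta.
\end{equation}

Combining \eqref{step1}--\eqref{step3}, we find
\[
Y=y(t_0)+\delta\lesssim(Y\delta)^{1/2}+\Lambda R.
\]
By Young's inequality there is $C_1\geq2$ with $Y\leq C_1(\delta+\Lambda R)$.
Thus
\[
y(t_0)=Y-\delta\leq(1-C_1^{-1})Y+\Lambda R,
\]
which is \eqref{hole} with $q=1-C_1^{-1}$.
\end{proof}

\section{The remote region $t\gtrsim L$}\label{sec:remote}

We now obtain the bound from which the iteration of \eqref{hole} starts.
Following \cite{Liu}, we let the radius decrease at a small constant speed.

\begin{Prop}\label{prop:remote}
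There is an absolute constant $0<\varepsilon<1$ such that
$T_+>(1+\varepsilon^{-1})L$ implies $y(L)\lesssim\Lambda L$.
\end{Prop}

\begin{proof}
Integrating \eqref{dV} over $[0,L]$ with $R=L$, and using
$|\cV_L(0)|\lesssim\Lambda L$, we get
\[
\tfrac\theta8\,y(L)\leq-\cV_L(L)+C\Lambda L.
\]
It therefore suffices to prove that $\cV_L(L)\geq-C\Lambda L$.

With $C_0\geq1$ from \eqref{Vsize}, let
\[
p:=2d-2,\qquad\varepsilon:=\frac\theta{16C_0p},\qquad
T:=(1+\varepsilon^{-1})L.
\]
For $L\leq t<T$ we put $R(t):=\varepsilon(T-t)\in(0,L]$ and
$f(t):=\cV_{R(t)}(t)$, so that $f(L)=\cV_L(L)$. By \eqref{dV} and \eqref{Vsize},
\[
f'\leq-\tfrac\theta8\,\cK+\varepsilon C_0(\cK+\Lambda)+C\Lambda(L/R)^p
\leq-\tfrac\theta{16}(\cK+\Lambda)+C\Lambda(L/R)^p.
\]
Again by \eqref{Vsize}, we have $-(\cK+\Lambda)\leq f/(C_0R)$, and hence
\[
f'\leq\frac{p\varepsilon}R\,f+C\Lambda(L/R)^p.
\]
Since $R'=-\varepsilon$, this means that
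\[
\frac d{dt}\big((R/L)^pf\big)\leq C\Lambda.
\]
Because $T<T_+$, the function $\cK$ is bounded on $[L,T]$. Thus $f(t)\to0$ as
$t\to T$ by \eqref{Vsize}. Integration over $[L,T)$ gives
$0\leq f(L)+C\varepsilon^{-1}\Lambda L$, as required.
\end{proof}

\section{Matching the regions: Proof of the theorems}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{th:apriori}]
We take $C_*\geq1+\varepsilon^{-1}$, so that Proposition \ref{prop:remote}
applies. Define
\[
\tau_0:=1,\qquad\tau_{k+1}:=(\tau_k/3)^{2d-1},\qquad
b_k:=\frac{y(\tau_kL)}{\Lambda L}.
\]
Since $5\leq2d-1\leq7$, an induction shows that
\begin{equation}\label{tau}
3^{-14^k}\leq\tau_k\leq4^{-k}.
\end{equation}
Let $m\geq0$ be the largest integer with $\tau_mL\geq1$. For $k<m$, Proposition
\ref{prop:hole} with $\sigma=\tau_k/3$ gives $b_{k+1}\leq qb_k+4^{-k}$. As
$b_0\lesssim1$ and $q\geq\frac12$, it follows that
\[
b_m\leq q^m\Big(b_0+\sum_{k\geq0}q^{-k-1}4^{-k}\Big)\leq q^m(b_0+4)\lesssim q^m.
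\]
On the other hand $\tau_{m+1}L<1$, so \eqref{tau} implies
$14^{m+1}>\log_3L\gtrsim\log\Lambda$. With $\kappa:=\log(1/q)/\log14>0$ we have
$q^m=14^{-\kappa m}\lesssim(\log\Lambda)^{-\kappa}$. Therefore
\[
y(1)\leq y(\tau_mL)=b_m\Lambda L
\lesssim\Lambda^{\frac d{d-1}}(\log\Lambda)^{-\kappa}.
\]
Enlarging $C_*$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:4d} and \ref{th:3d}]
Let $\mu\geq2$. By \eqref{class}, the data $(\mu u_0,n_0,v_0)$ satisfy
\eqref{size} with $\Lambda=A^2\mu^2$. Suppose that
$T_+>C_*\Lambda^{\frac1{d-1}}$. Then $T_+>1$, and Theorem \ref{th:apriori} gives
\begin{equation}\label{upper}
Z=1+y(1)\lesssim1+\mu^{\frac{2d}{d-1}}(\log\mu)^{-\kappa}.
\end{equation}
If $d=4$, Proposition \ref{prop:lower} gives $Z\gtrsim\mu^{8/3}$ for every
$c\geq1$. If $d=3$, we have $Z\gtrsim\mu^3$. This follows from Proposition
\ref{prop:lower} when $c\geq\mu$, and from Proposition \ref{prop:analytic} when
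$c\leq\mu$ and \eqref{analytic} holds. In all cases
\[
Z\gtrsim\mu^{\frac{2d}{d-1}}.
\]
The implicit constants and $\kappa$ depend only on $A$. Hence this contradicts
\eqref{upper} for $\mu\geq\mu_0(A)$, and we conclude that
\[
T_+\leq C_*(A\mu)^{\frac2{d-1}}.
\]
Finally, the map $(\psi,n,v)(t)\mapsto(\bar\psi,n,-v)(-t)$ preserves the system
\eqref{Z} and the conditions \eqref{class} and \eqref{analytic}. Thus $T_-$
obeys the same bound.
\end{proof}

\end{document}
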